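\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\E{\mathbf E}\def\P{\mathbf P}
\def\CE{\mathcal E}\def\CF{\mathcal F}\def\CG{\mathcal G}\def\CH{\mathcal H}
\def\CM{\mathcal M}\def\CA{\mathcal A}\def\CQ{\mathcal Q}\def\CT{\mathcal T}
\def\eps{\varepsilon}\def\fo{\mathfrak o}\def\scal#1{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ric}{Ric}\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Two-dimensional sigma models and the Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
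We study the equilibrium of the geometric stochastic heat equation on the two-dimensional lattice, for a class of homogeneous targets that contains the real hyperbolic spaces and Sol. In this critical dimension, renormalisation is predicted to move the metric of the target by the Ricci flow. We confirm the prediction in the following sense.
\begin{enumerate}
\item At every sufficiently low, fixed temperature, the height of the field at scale $r$ is asymptotically a free field. Its stiffness is given by the Ricci flow at time $\frac1{4\pi}\log r$.
\item Height differences at distance $r$ obey a central limit theorem. Their variance is asymptotic to an explicit multiple of $\log\log r$ that does not depend on the temperature.
\item In the weak coupling limit, the two-point law of the hyperbolic model is the heat kernel of the Ricci flow.
\end{enumerate}
The proof uses no expansion. It shows that the conductances generated by the field look Euclidean at every scale, although their contrast is unbounded.
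\end{abstract}

\section{Introduction}

The aim of this article is to describe the large scales of a random map from the plane into a curved space. Given a Riemannian manifold $(\CM,g)$, the natural law for a random $\CM$-valued map is the sigma model, formally
\[
\exp\Bigl(-\frac\beta2\int|\nabla u|_g^2\Bigr)\,du\;.
\]
Its Langevin dynamic is the geometric stochastic heat equation, namely the harmonic map flow driven by space-time white noise. When the domain is a circle, Bruned, Gabriel, Hairer and Zambotti \cite{BGHZ} showed that this equation has a canonical solution. The problem is then subcritical. Renormalisation leaves $g$ untouched, and curvature enters only through finitely many counterterms in the drift.

Dimension two is critical, so the theory used in \cite{BGHZ} does not apply, and the metric itself is expected to be renormalised. According to Polyakov \cite{Pol} for spheres and Friedan \cite{Fri} in general, the field seen at $\exp(\ell)$ lattice spacings should behave like a sigma model with metric $g_\ell$, where
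\begin{equation}\label{e:RF}
\partial_\ell g_\ell=-\frac1{2\pi}\Ric(g_\ell)\;,\qquad g_0=\beta g\;,
\end{equation}
for as long as the curvature remains small. For negatively curved targets this should describe all large scales at a fixed temperature \cite{AD}.

The prediction \eqref{e:RF} has been justified at the level of formal power series \cite{Ngu} and for the hierarchical $O(N)$ model \cite{GK}. Running couplings have also been derived for other critical models, see for example \cite{DG,CET,ABK}. For the hyperbolic sigma model on $\Z^2$, we know of two rigorous results. The convexity found by Spencer and Zirnbauer \cite{SZ} gives Gaussian upper bounds with the bare stiffness $\beta$, and Bauerschmidt, Helmuth and Swan \cite{BHS} proved a Mermin--Wagner theorem. Neither detects the flow. We are not aware of an earlier non-perturbative derivation of \eqref{e:RF} for a negatively curved target, or for one that is not Einstein.

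\subsection{Informal overview of main results}

Fix non-zero vectors $\alpha_1,\dots,\alpha_n$ spanning $\R^m$ and set $\bar\alpha=\sum_i\alpha_i$. Our target is $\CM=\R^m\times\R^n$, with coordinates $(t,s)$ and metric
\[
g=|dt|^2+\sum_i\exp(2\alpha_i\cdot t)\,ds_i^2\;.
\]
This is a left-invariant metric on a solvable Lie group. For $m=1$ and all $\alpha_i=1$ it is the hyperbolic space $\mathbb H^{n+1}$. For $m=1$ and $(\alpha_1,\alpha_2)=(1,-1)$ it is Sol, which is not Einstein. We call $t$ the \emph{height}.

The metric $\scal{A\,dt,dt}+\sum_i c_i\exp(2\alpha_i\cdot t)\,ds_i^2$ has Ricci tensor
\[
-\sum_i(\alpha_i\cdot dt)^2-\sum_i\scal{\alpha_i,A^{-1}\bar\alpha}\,c_i\exp(2\alpha_i\cdot t)\,ds_i^2\;.
\]
The solution of \eqref{e:RF} therefore stays in this family, with
\begin{equation}\label{e:A}
A(\ell)=\beta I+\frac\ell{2\pi}\sum_i\alpha_i\otimes\alpha_i\;.
\end{equation}
The constants $c_i$ can be removed by dilating the $s_i$, so $A(\ell)$ determines $g_\ell$ up to isometry. We will show that $A(\ell)$ is the stiffness of the height at scale $\exp(\ell)$.

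The mechanism is as follows. Given $t$, each $s_i$ is a free field in the medium $\exp(2\alpha_i\cdot t)$. Integrating it out adds to the Hessian of the action a long-range term, made of squared transfer currents. If the medium homogenises at a given scale to a scalar conductivity, then these currents do not depend on the value of that conductivity, and the scale contributes a universal amount to the stiffness. The main work is to prove this homogenisation at all scales.

\subsection{Formulation of main result}

Let $\Lambda=(\Z/N\Z)^2$ with $N\ge3$. For an edge $e=(x,y)$ and a function $f$ on $\Lambda$, write $\nabla_ef=f_y-f_x$ and $f_e=f_x+f_y$. The action of $u=(t,s)\colon\Lambda\to\CM$ is
\[
\mathcal S(u)=\beta\sum_e\Bigl(U(\nabla_et)+\frac12\sum_i\exp(\alpha_i\cdot t_e)(\nabla_es_i)^2\Bigr)\;,\qquad U(\tau)=\sum_{j=1}^m(\cosh\tau_j-1)\;.
\]
For $\mathbb H^{n+1}$ this is the usual action $\beta\sum_e(\cosh d(u_x,u_y)-1)$. The measure $\exp(-\mathcal S)\prod_x d\mathrm{vol}(u_x)$ is reversible for the lattice version of the geometric stochastic heat equation. It has infinite mass because of the symmetries of $\CM$. We fix these by imposing $\sum_xt_x=0$ and $s_0=0$, and write $\P$ for the resulting law of $t$. This law is invariant under all symmetries of $\Lambda$.

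For a non-zero $k\in\frac{2\pi}N\Z^2\cap(-\pi,\pi]^2$, set
\[
\hat C(k)=\sum_x\exp(-\mathrm ik\cdot x)\,\E[t_x\otimes t_0]\;,\qquad\lambda(k)=\sum_{j=1}^2(2-2\cos k_j)\;,\qquad\ell_k=\log_+\frac1{|k|}\;.
\]

\begin{theorem}\label{theo:main}
There exists $\beta_0$ with the following property. For every $\eps>0$ there is $K$ such that, for all $\beta\ge\beta_0$, all $N$, and all $k\ne0$ with $\beta+\ell_k\ge K$,
\[
(1-\eps)\frac{A(\ell_k)^{-1}}{\lambda(k)}\le\hat C(k)\le(1+\eps)\frac{A(\ell_k)^{-1}}{\lambda(k)}\;.
\]
\end{theorem}

This covers both the weak coupling limit $\beta\to\infty$ and the infrared limit $k\to0$ at fixed $\beta$. The fluctuations are also Gaussian. Below, $|x|$ is the distance from $x$ to $0$ in $\Lambda$.

\begin{theorem}\label{theo:CLT}
The following limits in law hold uniformly in $\beta\ge\beta_0$ and $N$, together with convergence of the covariances.
\begin{enumerate}
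\item Let $\psi\in C_c^\infty(\R^2)$ with $\int\psi=0$. As $r\to\infty$ and $N/r\to\infty$,
\[
A(\log r)^{1/2}\sum_xr^{-2}\psi(x/r)(t_x-t_0)\;\Rightarrow\;\mathcal N\bigl(0,\scal{\psi,(-\Delta)^{-1}\psi}I\bigr)\;.
\]
\item Set $\Sigma(x)=\frac1\pi\int_0^{\log|x|}A(\ell)^{-1}d\ell$. Then $\Sigma(x)^{-1/2}(t_x-t_0)\Rightarrow\mathcal N(0,I)$ as $|x|\to\infty$.
\end{enumerate}
\end{theorem}

In particular, for $\mathbb H^{n+1}$ and every fixed $\beta\ge\beta_0$,
\[
\Var(t_x-t_0)\sim\frac2n\log\log|x|\;.
\]
Our last result makes no reference to coordinates. Let $\P^o$ be the sigma model pinned at $u_0=o$, where $o$ is the origin of $\CM$.

\begin{theorem}\label{theo:heat}
Let $\CM=\mathbb H^{n+1}$ and let $\beta\to\infty$, with $\log N=O(\beta)$ and $\beta^{-1}\log|x|\to\vartheta\in(0,\infty)$. Under $\P^o$, the law of $u_x$ converges to that of hyperbolic Brownian motion started at $o$, at time
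\[
v=\frac2n\log\Bigl(1+\frac{n\vartheta}{2\pi}\Bigr)\;.
\]
\end{theorem}

This is the limiting law of the diffusion with generator $\frac1{2\pi}\Delta_{g_\ell}$, run from $\ell=0$ to $\ell=\log|x|$. There is no smallness assumption on $\vartheta$.

\begin{remark}
If $\bar\alpha=0$, as for Sol, then height differences have the same law under $\P$ and $\P^o$. In general the two laws differ by the linear tilt \eqref{e:tilt}, which we control only in the regime of Theorem~\ref{theo:heat}.
\end{remark}

\begin{remark}
Our results concern the equilibrium measure, and we do not construct the two-dimensional dynamic. The proof relies on log-concavity, so it does not cover general targets, and in particular not spheres.
\end{remark}

\subsection{Structure of the article}

In Section~\ref{sec:convex} we integrate out $s$ as in \cite{SZ}; see also \cite{DSZ} for the spanning tree form of the convexity. This reduces the problem to the study of a random Hessian, in the spirit of Naddaf and Spencer \cite{NS}. Section~\ref{sec:pot} collects deterministic estimates, based on planar duality and Widman's hole-filling argument \cite{Wid}.

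Section~\ref{sec:hom} is the core of the article. It proves homogenisation by an induction on the scale. The closest earlier work is that of Biskup, Ding and Goswami \cite{BDG}, who combine duality and concentration to estimate resistances in the exponential of a Gaussian free field. Here the field is not Gaussian, and we need a sharp limit. The main results are proved in Section~\ref{sec:proofs}.

Unless stated otherwise, the constants $c,C$ do not depend on $\beta$, $N$, $k$ or the scale. We always assume $\beta\ge1$.

\section{Reduction to a log-concave field}\label{sec:convex}

Edges are identified with their midpoints. We write $\|\nabla f\|$ for the $\ell^2$ norm of the gradient, and $\|\nu\|_{-1}$ for the dual norm on functions of zero sum.

Given a real function $b$ on $\Lambda$, the \emph{medium} $b$ consists of the conductances $a_e=\exp(b_e)$. We set
\[
\CE(v;F)=\sum_{e\in F}a_e(\nabla_ev)^2\;,
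\]
omit $F$ when it contains all edges, and write $\CE(v,w)$ for the bilinear form. We call $F\mapsto\CE(v;F)$ the energy measure of $v$.

Let $\CT$ be the determinant of $\CE$ on $\{v_0=0\}$. By the matrix-tree theorem it does not depend on the choice of the root $0$. Let $Y$ be the orthogonal projection onto $\{\sqrt a\,\nabla v\}$ in the $\ell^2$ space of edges; this is the transfer current matrix of \cite{BP}. Finally, set
\[
\Gamma(f,h)=\frac14\sum_{e,e'}Y(e,e')^2(f_e-f_{e'})(h_e-h_{e'})\;.
\]
A superscript $i$ refers to the medium $b=\alpha_i\cdot t$.

\begin{lemma}\label{lem:hess}
The law $\P$ has density proportional to $\exp(-S)$, where $S=\beta\sum_eU(\nabla_et)+\frac12\sum_i\log\CT^i$. The Hessian of $S$ is
\begin{equation}\label{e:H}
H(f,f)=\beta\sum_e\scal{U''(\nabla_et)\nabla_ef,\nabla_ef}+\sum_i\Gamma^i(\alpha_i\cdot f,\alpha_i\cdot f)\ge\beta\|\nabla f\|^2\;.
\end{equation}
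Furthermore, the derivative of $Y$ with respect to $b$ satisfies $\|\partial_hY\|_{HS}^2=\Gamma(h,h)$.
\end{lemma}

\begin{proof}
The first claim is a Gaussian integration. Write also $h$ for the diagonal matrix $(h_e)$. With $\nabla$ restricted to $\{v_0=0\}$, we have $Y=\sqrt a\,\nabla(\nabla^\top a\nabla)^{-1}\nabla^\top\sqrt a$. Hence
\[
\partial_h\log\CT=\tr(hY)\;,\qquad2\,\partial_hY=(1-Y)hY+Yh(1-Y)\;.
\]
It follows that $\partial_h^2\log\CT=2\|\partial_hY\|_{HS}^2=\|(1-Y)hY\|_{HS}^2=\frac12\|[h,Y]\|_{HS}^2=2\Gamma(h,h)$.
\end{proof}

We use three standard consequences of \eqref{e:H}, see \cite{BL,Mau,BoL}. For locally Lipschitz $F$, events $\CA$ and functions $\nu$ of zero sum,
\begin{gather}
\Var F\le\E\scal{DF,H^{-1}DF}\;,\label{e:BL}\\
\P(\CA)\,\E\exp\bigl(\tfrac\beta4d(t,\CA)^2\bigr)\le1\;,\label{e:conc}\\
\E\exp\scal{\nu,t}\le\exp\bigl(\|\nu\|_{-1}^2/2\beta\bigr)\;.\label{e:subG}
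\end{gather}
Here $d(t,t')=\|\nabla(t-t')\|$. By \eqref{e:subG}, $U''(\nabla_et)=I+O(1/\beta)$ in $L^2$.

The Hessian controls its own fluctuations, in the following sense.

\begin{lemma}\label{lem:self}
For $Y=Y^i$ and every deterministic symmetric kernel $M$,
\[
\Var\sum_{e,e'}Y(e,e')^2M(e,e')\le4\,\E\sum_{e,e'}Y(e,e')^2|M(e,e')|^2\;.
\]
\end{lemma}

\begin{proof}
We may assume that $M$ is real. By Cauchy--Schwarz and Lemma~\ref{lem:hess}, the derivative of the sum in the direction $f$ is at most $2(\sum Y^2M^2)^{1/2}H(f,f)^{1/2}$. Now apply \eqref{e:BL}.
\end{proof}

It therefore makes sense to compare $H$ with its mean $\CH=\E H$.

\begin{lemma}\label{lem:sandwich}
Let $f\ne0$ be deterministic with zero sum, and set $\nu=\CH f$ and $v=\scal{f,\CH f}$. Then
\[
v\le\Var\scal{\nu,t}\le\E\scal{\nu,H^{-1}\nu}\le v+\beta^{-1}\E\|(H-\CH)f\|_{-1}^2\;.
\]
For real $f$, the total variation distance between the law of $\scal{\nu,t}$ and $\mathcal N(0,v)$ is at most $2(v^{-1}\Var\scal{\nu,t}-1)^{1/2}$.
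\end{lemma}

\begin{proof}
The complex case follows from the real one. Set $X=\scal{\nu,t}$ and $Z=\partial_fS$. Integration by parts gives $\E Z^2=v$ and $\E[Z\phi(X)]=v\,\E\phi'(X)$. Hence $\E(X-Z)^2=\Var X-v$, which is the first inequality. It also gives
\[
|\E[v\phi'(X)-X\phi(X)]|\le\|\phi\|_\infty(\Var X-v)^{1/2}\;,
\]
and the last claim follows by Stein's method \cite{CGS}. The second inequality is \eqref{e:BL}. For the third, take expectations in
\[
\scal{\nu,H^{-1}\nu}=2\scal{\nu,f}-H(f,f)+\scal{\nu-Hf,H^{-1}(\nu-Hf)}\;.\qedhere
\]
\end{proof}

\section{Potential theory in a rough medium}\label{sec:pot}

In this section the medium is deterministic and arbitrary. Scales $r\ge4$ are powers of two, and $B(x,r)$ is the closed ball for the supremum norm. All boxes are assumed small enough to embed in the torus. The dual lattice carries the conductances $1/a_e$, and a star denotes dual quantities. Lemmas~\ref{lem:circuit} and~\ref{lem:hole} also hold with the two lattices exchanged.

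\subsection{Capacities and hole filling}

\begin{definition}
A \emph{constraint} $\fo$ of mesh $\rho$ assigns a closed interval to each closed square of the grid $\rho\Z^2$. We require that all but finitely many intervals equal $\{0\}$, and that the intervals of squares with a common corner have a common point.

At scale $r$, a function $v$ is admissible if $v(y)$ lies in the interval of every square containing $y/r$. We write $\mathsf m(\fo,r)$ for the minimal energy of such a function. The minimiser is unique.
\end{definition}

A special case is the capacity $\kappa(x,r)$. It is the minimal energy of a function equal to $1$ on $B(x,r)$ and to $0$ at distance at least $2r$ from $x$. We measure the quality of the medium by
\[
W(x,r)=\bigl(\kappa(x,r)+\kappa(x,4r)\bigr)\bigl(\kappa^*(x,r)+\kappa^*(x,4r)\bigr)\;.
\]
This does not change when all conductances are multiplied by a constant.

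\begin{lemma}\label{lem:circuit}
Let $F$ be the annulus $\{r\le|y-x|_\infty\le2r\}$. For every $v$ there is a simple circuit in $F$, surrounding $x$, on which $(\osc v)^2\le\kappa^*(x,r)\CE(v;F)$. In particular,
\begin{equation}\label{e:dual}
\kappa(x,r)\,\kappa^*\bigl(x+(3r/2,0),r\bigr)\ge1\;.
\end{equation}
\end{lemma}

\begin{proof}
Let $w$ be the minimiser for $\kappa^*(x,r)$. For $\tau\in(0,1)$, the outer boundary of the central component of $\{w>\tau\}$ is a simple circuit in $F$. Averaged over $\tau$, the variation of $v$ along it is at most $\sum_{e\in F}|\nabla_ev||\nabla_{e^*}w|$. The first claim follows by Cauchy--Schwarz.

For \eqref{e:dual}, apply this around $x+(3r/2,0)$ to the minimiser for $\kappa(x,r)$. That function takes both values $0$ and $1$ on every such circuit.
\end{proof}

\begin{lemma}\label{lem:hole}
Let $v$ be harmonic in $B(x,8r)$, or the minimiser of a constraint whose squares have side at least $32r$ in lattice units. Then
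\begin{align}
\bigl(\osc_{B(x,3r)}v\bigr)^2&\le\kappa^*(x,4r)\,\CE(v;B(x,8r))\;,\label{e:osc}\\
\CE(v;B(x,r/2))&\le\frac{1+2W(x,r)}{2+2W(x,r)}\,\CE(v;B(x,8r))\;.\label{e:hole}
\end{align}
\end{lemma}

\begin{proof}
We treat the constrained case, the other being simpler. Let $J$ be the smallest interval containing the values of $v$ on the circuit given by Lemma~\ref{lem:circuit} at scale $4r$. A square with a vertex inside the circuit also has one on it, so its interval meets $J$. Truncating $v$ to $J$ inside the circuit thus preserves the constraint and does not increase the energy. By uniqueness it leaves $v$ unchanged, which gives \eqref{e:osc}.

The squares concerned have a common corner. By Helly's theorem, some $c\in J$ lies in all their intervals. If $\chi$ is the minimiser for $\kappa(x,r)$, then $v+\chi(c-v)$ is admissible. Its increments vanish on $B(x,r/2)$ and agree with those of $v$ outside $B(x,3r)$. In between, their squares are at most $2(\nabla v)^2+2|J|^2(\nabla\chi)^2$. Comparing energies, we obtain
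\[
\CE(v;B(x,r/2))\le(1+2W(x,r))\,\CE\bigl(v;B(x,8r)\setminus B(x,r/2)\bigr)\;,
\]
which is \eqref{e:hole}.
\end{proof}

\subsection{Transfer currents}

Let $G_{y,y'}$ be the potential of a unit current, so that $\CE(G_{y,y'},v)=v(y)-v(y')$ for all $v$. Given a set of edges $F$ and a vertex $x$, consider the $\ell^2(F)$-valued function
\begin{equation}\label{e:V}
V(y)=\bigl(\sqrt{a_{e'}}\,\nabla_{e'}G_{y,x}\bigr)_{e'\in F}\;.
\end{equation}
For $\omega\in\ell^2(F)$ one has $\sqrt a\,\nabla\scal{\omega,V}=Y\omega$. Therefore $V$ is harmonic away from $F$, and $\scal{\omega,V}$ has energy at most $|\omega|^2$. The energy measure of $V$ is $\mu^F(e)=\sum_{e'\in F}Y(e,e')^2$.

We will also use the following discrete Leibniz formula. If a vector-valued $V$ is harmonic on the support of $\zeta$, then
\begin{equation}\label{e:Leib}
\sum_e\zeta_e\,a_e|\nabla_eV|^2=-\CE(\zeta,|V|^2)\;.
\end{equation}

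\begin{lemma}\label{lem:current}
If $F$ is disjoint from $B(x,9r)$, then $\CE(G_{y,y'};F)\le\kappa^*(x,4r)$ for all $y,y'\in B(x,3r)$, and $\mu^F(B(x,r/2))\le4W(x,r)$.
\end{lemma}

\begin{proof}
We have $\CE(G_{y,y'};F)=|V(y)-V(y')|^2$. The first claim thus follows from \eqref{e:osc}, applied to $\scal{\omega,V}$ for unit vectors $\omega$.

Now take $\zeta=\chi^2$ in \eqref{e:Leib}, with $\chi$ the minimiser for $\kappa(x,r)$. By Cauchy--Schwarz, the left hand side is at most $8\kappa(x,r)\sup_{B(x,3r)}|V|^2$. Since $V(x)=0$, this is at most $8W(x,r)$. On the other hand, it is at least $2\mu^F(B(x,r/2))$.
\end{proof}

\subsection{Perturbations of the medium}

Fix an exponent $\gamma\in(0,1]$, to be chosen later. A measure $\mu$ on the edges is \emph{$(D,r)$-spread} if, for all $y$ and all $\rho\ge1$, it gives $B(y,\rho)$ at most a fraction $D(\rho/r)^\gamma$ of its total mass.

Write $\bar h$ for the average of $h$ over $B(0,r)$. Write $h^{(p)}$ for the function obtained by averaging $h$ over the dyadic squares of side $2^{-p}r$, with $h^{(p)}=h$ if $2^p\ge r$. The next result is a form of Trudinger's inequality.

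\begin{lemma}\label{lem:trud}
Let $\mu$ be a $(D,r)$-spread probability measure on the edges of $B(0,Lr)$. With norms taken over $B(0,(L+2)r)$,
\begin{align}
\int|h_e-h_e^{(p)}|^2\,d\mu&\le CD\,2^{-\gamma p}\|\nabla h\|^2\;,\label{e:coarse}\\
\log\int\exp\bigl(\pm(h_e-2\bar h)\bigr)d\mu&\le C_{D,L}\bigl(\|\nabla h\|+\|\nabla h\|^2\bigr)\;.\label{e:trud}
\end{align}
\end{lemma}

\begin{proof}
On a dyadic square $Q$ of side $2^{-p}r$, Poincar\'e's inequality bounds $|h^{(p+1)}-h^{(p)}|^2$ by $C$ times the Dirichlet energy of $h$ in $Q$. The edges meeting $Q$ have mass at most $CD2^{-\gamma p}$. Summing over $Q$, and then over the generations, gives \eqref{e:coarse}.

We also have $|h^{(p)}-\bar h|^2\le C_L(1+p)\|\nabla h\|^2$. This is the usual logarithmic bound on the resistance between the uniform measures on two squares. By Chebyshev's inequality,
\[
\mu\bigl(|h_e-2\bar h|^2>C_L(1+p)\|\nabla h\|^2\bigr)\le CD2^{-\gamma p}\;.
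\]
Hence $(h_e-2\bar h)/\|\nabla h\|$ has Gaussian tails under $\mu$, and \eqref{e:trud} follows.
\end{proof}

For a constraint that does not admit the zero function, set
\[
X=\log\mathsf m(\fo,r)-2\bar b\;,\qquad X^*=\log\mathsf m^*(\fo,r)+2\bar b\;.
\]
Suppose that the energy measure of the minimiser in the medium $b$ is $(D,r)$-spread. Using this minimiser as a competitor in the medium $b+h$ gives
\begin{equation}\label{e:stab}
X(b+h)\le X(b)+C_{D,\fo}\bigl(\|\nabla h\|+\|\nabla h\|^2\bigr)\;,
\end{equation}
and the same holds for $X^*$.

In $W(x,r)$ the averages cancel, and only the values of $h$ on the annulus $F=\{r/2\le|y-x|_\infty\le10r\}$ matter. These values extend to $B(x,10r)$ with comparable Dirichlet energy. So, if the four minimisers in $W(x,r)$ have $(D,r)$-spread energy measures in the medium $b$, then
\begin{equation}\label{e:stabW}
\log W(x,r)(b+h)\le\log W(x,r)(b)+C_D\bigl(\|\nabla h\|_F+\|\nabla h\|_F^2\bigr)\;.
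\end{equation}

\section{Homogenisation at all scales}\label{sec:hom}

From now on $b=\alpha_i\cdot t$ for some $i$, with $t$ distributed according to $\P$. The argument is an induction with three parts. Bounds on $W$ below a given scale yield concentration at that scale. Concentration forces a Euclidean limit. That limit returns a bound on $W$ with an absolute constant.

\subsection{Identification of the limit}

\begin{definition}
Consider a sequence of parameters $(\beta,N,r)$ with $r\to\infty$ and $N/r\to\infty$. It \emph{concentrates} if the following quantities tend to zero in probability:
\begin{itemize}
\item the differences between $X$, $X^*$ and their medians, for each constraint with dyadic mesh and rational or infinite endpoints;
\item the difference between the averages of $b$ over $B(0,r)$ and $B(rz,r)$, for each dyadic $z$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:limit}
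There is an absolute constant $W_*$ with the following property. Consider a sequence that concentrates. Suppose that, for some $W_0$ and every dyadic $\rho<1$, eventually $\P(W(0,\rho r)\le W_0)\ge\frac12$. Then:
\begin{enumerate}
\item $\P(W(0,r)\le W_*)\to1$.
\item In probability, vaguely on $\{x\ne y\}\subset\R^2\times\R^2$,
\[
\sum_{e,e'}Y(e,e')^2\,\delta_{(e/r,e'/r)}\;\to\;\frac{dx\,dy}{2\pi^2|x-y|^4}\;.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We may pass to subsequences and realise all the media on one probability space. Rescale space by $r$. Multiply the conductances by $\exp(-2\bar b)$, and then by a deterministic constant such that $\kappa(0,1)$ has median $1$. This affects neither $W$ nor $Y$.

Along a subsequence, almost surely, each of our countably many minimal energies equals a deterministic number times $1+o(1)$, and these numbers converge in $[0,\infty]$. By the symmetries of $\P$, they may be taken invariant under dyadic translations and the quarter turn. We fix such a realisation and index the sequence by $j$.

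\smallskip\emph{Step 1: the capacities are bounded.}
Let $\zeta$ be $1$-Lipschitz and supported in $B(0,R)$, and let $\rho\le R$ be dyadic. Let $\chi_z$ be the minimiser for $\kappa(z,\rho)$, where $z\in\rho\Z^2$, and set $v=\sum_z\zeta(z)\chi_z/\sum_z\chi_z$. The denominator is at least $1$, and boundedly many terms contribute at each edge. Hence $|\nabla_ev|\le C\rho\sum_z|\nabla_e\chi_z|$, and
\begin{equation}\label{e:glue}
|v-\zeta|\le C\rho\;,\qquad\CE(v)\le CR^2\max_{z\in B(0,CR)}\kappa(z,\rho)\;.
\end{equation}
Take for $\zeta$ a multiple of a cutoff function. For $\rho$ small compared with $\rho_1$, this gives $\kappa(0,\rho_1)\le C\kappa(0,\rho)$ eventually, and likewise for the dual. For any dyadic $\rho_1,\rho_2$ we thus have, eventually,
\[
\kappa(0,\rho_1)\kappa^*(0,\rho_2)\le C\kappa(0,\rho)\kappa^*(0,\rho)\le CW_0\;.
\]
Now $\kappa(0,1)\to1$, and $\liminf\kappa^*(0,1)\ge1$ by \eqref{e:dual}. So the limits of all primal and dual capacities are bounded by $CW_0$.

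\smallskip\emph{Step 2: the limiting energy.}
Write $v_j\to\zeta$ for uniform convergence with supports in a fixed bounded set. Given $\zeta\in C_c(\R^2)$, choose a constraint $\fo_p$ of mesh $2^{-p}$ as follows. A square $Q$ on which $\zeta$ vanishes receives $\{0\}$. Any other square receives a rational interval between the $2^{-p}$- and the $2^{1-p}$-neighbourhood of $\zeta(Q)$. Set $\CF(\zeta)=\sup_p\lim_j\mathsf m(\fo_p)$.

Suppose that $v_j\to\zeta$, with error $\eps_j$. Then $\mathrm{sgn}(v_j)(|v_j|-\eps_j)_+$ is eventually admissible for $\fo_p$, so
\begin{equation}\label{e:liminf}
\liminf\CE(v_j)\ge\CF(\zeta)\;.
\end{equation}
A diagonal sequence of minimisers gives $\zeta_j\to\zeta$ with $\CE(\zeta_j)\to\CF(\zeta)$. We call this a recovery sequence. After composing with $1$-Lipschitz maps and multiplying by constants tending to $1$, we may assume that $\zeta_j=\zeta$ wherever $\zeta\in\{0,1\}$.

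Thus $\CF$ is the $\Gamma$-limit of the energies. It is therefore lower semicontinuous, convex and quadratic \cite{DM}. It is invariant under the quarter turn and under dyadic translations, hence under all translations by semicontinuity. If $\zeta,\zeta'$ have disjoint supports, then $\CF(\zeta\pm\zeta')\le\CF(\zeta)+\CF(\zeta')$, so they are orthogonal. By \eqref{e:glue}, $\CF(\zeta)\le CW_0R^2\mathrm{Lip}(\zeta)^2$ for $\zeta$ supported in $B(0,R)$.

On $C_c^\infty$, the form $\CF$ is therefore convolution with a distribution supported at the origin. Its symbol is an even polynomial. The last bound shows that $\CF$ is bounded on the dilates of any test function, so this polynomial is homogeneous of degree two. By the quarter turn,
\[
\CF(\zeta)=\sigma\int|\nabla\zeta|^2
\]
for some $\sigma\ge0$. The formula extends to $C_c$, because mollification does not increase $\CF$ and $\CF$ is lower semicontinuous.

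Recovery sequences of a fixed smooth cutoff show that
\begin{equation}\label{e:kappa}
\lim\kappa(0,\rho)\le C_*\sigma
\end{equation}
for every $\rho$, with an absolute constant $C_*$. In particular $\sigma>0$.

\smallskip\emph{Step 3: harmonic functions.}
Let $\zeta\in C_c^\infty$, and let $\Omega$ be an open set containing the closure of $\{\zeta\notin\{0,1\}\}$. Suppose that $w_j\to w$ locally uniformly on $\Omega$, with locally bounded energy. Then $w\in H^1_{\rm loc}(\Omega)$ and
\begin{equation}\label{e:ws}
\CE(\zeta_j,w_j)\to\sigma\int\nabla\zeta\cdot\nabla w\;.
\end{equation}
Indeed, we can multiply $w_j$ by the recovery sequence of a cutoff, apply \eqref{e:liminf} to $\zeta_j+\delta w_j$, and let $\delta\to0^\pm$.

Suppose next that $V_j$ is vector-valued and harmonic on $\Omega$, with locally bounded energy, and that $|V_j|^2\to\Phi$ locally uniformly. By \eqref{e:Leib} and \eqref{e:ws}, the energy measures of $V_j$ converge vaguely to $\frac\sigma2\Delta\Phi$.

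Finally, let $v_j$ be real and harmonic on a connected set $\Omega$, with locally bounded energy. By Step 1, we can iterate Lemma~\ref{lem:hole} over any fixed number of scales. This bounds the oscillation of $v_j$ on boxes of size $\rho$ by a positive power of $\rho$, for all large $j$. The bound depends on $v_j$ only through its energy. Modulo constants, a subsequence therefore converges locally uniformly to some $v$. By the above, $v$ is harmonic and the energy measures converge to $\sigma|\nabla v|^2dx$.

\smallskip\emph{Step 4: the dual capacity.}
Write $\kappa^*=\lim\kappa^*(0,\rho)$. The conjugate of the dual minimiser is a multivalued harmonic function on the annulus. Its period and its energy both equal $\kappa^*(0,\rho)$. Apply Step 3 on simply connected pieces of the annulus. We obtain a function $v$ with period $\kappa^*$ and $\sigma\int|\nabla v|^2\le\kappa^*$.

The variation of $v$ along every concentric square is at least $\kappa^*$. Hence $\int|\nabla v|^2\ge c_*(\kappa^*)^2$ with an absolute $c_*>0$, and so $\kappa^*\le1/(c_*\sigma)$. Together with \eqref{e:kappa}, this proves the first claim with $W_*=5C_*/c_*$.

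\smallskip\emph{Step 5: the transfer currents.}
Let $y_j\to y$ and $x_j\to x$ be vertices, with $y\ne x$. The potentials $G_{y_j,x_j}$ have locally bounded energy off $\{x,y\}$. To see this on a small box avoiding $x$ and $y$, write the potential as a sum along a chain of close points avoiding the box, and apply Lemma~\ref{lem:current} to each term.

Let $G$ be a limit given by Step 3. By the maximum principle on the torus, $G$ is bounded below near $y$, bounded above near $x$, and bounded at infinity. By the theorems of B\^ocher and Liouville, it is a multiple of $\log(|\cdot-x|/|\cdot-y|)$, up to a constant. Apply \eqref{e:ws} with $\zeta=1$ near $y$ and $\zeta=0$ near $x$. This shows that the multiple is $1/(2\pi\sigma)$. We denote the limit by $\bar G_{y,x}$.

Now let $0\le\psi\le1$ be continuous with compact support, and let $\Omega$ be a box around $x$ that is small compared with its distance to that support. Define $V_j$ by \eqref{e:V}, with the component $e'$ multiplied by $\sqrt{\psi(e')}$. Its energy on $\Omega$ is bounded by Lemma~\ref{lem:current}. The oscillation bound of Step 3 applies to $\scal{\omega,V_j}$ uniformly over unit vectors $\omega$. Hence, locally uniformly in $y\in\Omega$,
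\[
|V_j(y)|^2\to\Phi(y)=\sigma\int\psi\,|\nabla\bar G_{y,x}|^2\;.
\]
By Step 3, the energy measure $\sum_{e'}\psi(e')Y(\cdot,e')^2$ of $V_j$ converges on $\Omega$ to
\[
\frac\sigma2\Delta\Phi(y)=\int\psi(z)\,\Bigl|\frac1{2\pi}\nabla^2\log|y-z|\Bigr|^2dz=\int\frac{\psi(z)\,dz}{2\pi^2|y-z|^4}\;.
\]
This proves the second claim.
\end{proof}

\subsection{The induction on the scale}

Fix $W_0\ge2W_*$ that is also at least four times the supremum of $W$ for the constant medium. Set $\theta=\frac{1+2W_0}{2+2W_0}$, and define $\gamma$ by $16^{-\gamma}=\sqrt\theta$.

Given $L\ge1$ and $r$, let $p_*\ge1$ be the smallest integer with the following property. For every $p\ge p_*$ such that $\rho=16^{-p}r\ge4$, and every $x\in\rho\Z^2\cap B(0,(L+1)r)$, at least half of the numbers
\[
W(x,16^{-q}r)\;,\qquad1\le q\le p\;,
\]
are at most $W_0$. Set $\mathsf D=16^{\gamma p_*}$. Each such scale gains a factor $\theta$ in \eqref{e:hole}, and the boxes $B(x,\rho/2)$ cover $B(0,Lr)$. This has two deterministic consequences.
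\begin{itemize}
\item[(a)] Consider a constraint of mesh at least $1/L$, supported in $[-L,L]^2$. At scale $r$, the energy measures of its primal and dual minimisers are $(C_L\mathsf D,r)$-spread.
\item[(b)] Let $\mu$ be the energy measure of a function harmonic in $B(0,r)$. Then $\mu(B(y,\rho))\le C\mathsf D(\rho/r)^\gamma\mu(B(0,r))$ for $y\in B(0,r/4)$ and $1\le\rho\le r/4$.
\end{itemize}
Set $D_0=16^\gamma C_8$, where $C_8$ is the constant in (a) for $L=8$. Let $\CG(x,r)$ be the event that $W(x,r)\le W_0/2$ and that the four minimisers in $W(x,r)$ have $(D_0,r)$-spread energy measures.

\begin{lemma}\label{lem:chain}
There are $\beta_1$ and $c>0$ such that the following holds. Suppose that $\beta\ge\beta_1$, that $N\ge10Lr$, and that $\P(\CG(0,r'))\ge\frac9{10}$ for all scales $r'<r$. Then
\[
\P(p_*>p)\le CL^2\exp(-c\beta p)\qquad\text{for all }p\ge1\;.
\]
Furthermore, a sequence satisfying these assumptions, with $\beta$, $r$ and $N/r$ tending to infinity, concentrates.
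\end{lemma}

\begin{proof}
Fix $x$ and $p$. Let $\CA$ be the event that at least $\frac45p$ of the events $\CG(x,16^{-q}r)$, $q\le p$, occur. By Markov's inequality, $\P(\CA)\ge\frac12$.

By \eqref{e:stabW} there is $\delta>0$ with the following property. On $\CG$, a perturbation of $t$ whose Dirichlet energy on the corresponding annulus is at most $\delta$ keeps $W$ below $W_0$. Each edge belongs to at most two of our annuli. So if $d(t,\CA)^2<\delta p/10$, then at least $\frac35p$ of the numbers $W(x,16^{-q}r)$ are at most $W_0$.

By \eqref{e:conc}, this fails with probability at most $2\exp(-\beta\delta p/40)$. There are at most $CL^216^{2p}$ points $x$, so a union bound gives the first claim.

For the second claim, fix a constraint and $\eps>0$, and let $q_\eps$ be an $\eps$-quantile of $X$. The event $\CA=\{X\le q_\eps,\ p_*=1\}$ eventually has probability at least $\eps/2$. By \eqref{e:conc}, $d(t,\CA)\le\beta^{-1/4}$ with probability tending to $1$. In that case (a) and \eqref{e:stab} give $X\le q_\eps+o(1)$. As $\eps$ is arbitrary, $X$ concentrates, and so does $X^*$. The averages of $b$ are covered by \eqref{e:subG}.
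\end{proof}

\begin{proposition}\label{prop:all}
There are $\beta_0$ and $R_0$ such that $\P(\CG(0,r))\ge\frac9{10}$ whenever $\beta\ge\beta_0$ and $r\le N/R_0$.
\end{proposition}

\begin{proof}
Otherwise there is a sequence with $\beta\to\infty$ and $N/r\to\infty$ along which $r$ is the smallest scale where the bound fails. Lemma~\ref{lem:chain} applies, so the four energy measures are $(D_0,r)$-spread with probability tending to $1$.

If $r$ stays bounded, then the normalised medium on $B(0,10r)$ converges to the constant one by \eqref{e:subG}. If $r\to\infty$, then the sequence concentrates and Proposition~\ref{prop:limit} applies. In both cases $\P(W(0,r)\le W_0/2)\to1$, which is a contradiction.
\end{proof}

We enlarge $\beta_0$ so that $\E\mathsf D^8\le C_L$ and $\E W(0,r)^8\le C$ at these scales. The first bound comes from Lemma~\ref{lem:chain}. The second comes from \eqref{e:stabW} and \eqref{e:conc}, with $\CA=\CG(0,r)$. Set
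\[
\mu_r(e)=\sum_{e':\,|e'-e|_\infty\ge r}Y(e,e')^2\;.
\]

\begin{lemma}\label{lem:mom}
For $\beta\ge\beta_0$, all $\frac12\le r\le N$ and all $1\le\rho\le2r$,
\[
\E\mu_r(B(0,r))^4\le C\;,\qquad\E\mu_r(e)\le Cr^{-2}\;,\qquad\E\mu_r(B(0,\rho))^2\le C(\rho/r)^{2+\gamma}\;.
\]
\end{lemma}

\begin{proof}
Since $\mu_r(e)\le Y(e,e)\le1$, we may assume that $r$ is large. Choose a scale $r'$ comparable to $r$, with $32r'\le r$ and $2r'\le N/R_0$. On $B(0,r')$ we have $\mu_r\le\mu^F$, where $F$ is the complement of $B(0,18r')$. By Lemma~\ref{lem:current}, $\mu_r(B(0,r'))\le4W(0,2r')$. Translation invariance now gives the first two bounds, and also the third when $\rho>r'/4$.

For smaller $\rho$, translation invariance gives
\[
\E\mu_r(B(0,\rho))^2\le C(\rho/r)^2\,\E\Bigl[\mu^F(B(0,r'))\max_{y\in B(0,r'/4)}\mu^F(B(y,\rho))\Bigr]\;.
\]
The measure $\mu^F$ is a sum of energy measures of harmonic functions. By (b), the last expectation is at most $C(\rho/r)^\gamma\,\E[\mathsf D\,W(0,2r')^2]$.
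\end{proof}

\section{Proof of main results}\label{sec:proofs}

Before proving the theorems, we estimate the mean and the fluctuations of $\Gamma$ one scale at a time.

\subsection{The contribution of a single scale}

Let $f_k(x)=N^{-1}\exp(\mathrm ik\cdot x)$. For $l\ge0$, let $\Gamma_l$ be the part of $\Gamma$ coming from pairs with $2^{l-1}\le|e-e'|_\infty<2^l$. For $p\ge1$, let $\CQ_p$ be the set of momenta with $2^{-p-1}<|q|_\infty\le2^{-p}$, and let $\CQ_0$ contain those with $|q|_\infty>\frac12$. For fixed $k$, set
\[
w_l=\min(4^{-l},|k|^2)\;,\qquad\Theta_{l,p}=\sum_{q\in\CQ_p}\lambda(q)^{-1}\Var\Gamma_l(f_k,f_{-q})\;.
\]
Note that $\sum_lw_l\le C|k|^2(1+\ell_k)$.

\begin{lemma}\label{lem:scale}
For $\beta\ge\beta_0$,
\begin{equation}\label{e:rough}
0\le\E\Gamma_l(f_k,f_{-k})\le Cw_l\;,\qquad\Theta_{l,p}\le C2^{-\gamma|l-p|}w_l\;.
\end{equation}
Consider moreover a sequence with $r=2^l$ that concentrates, with $2^l|k|\to0$ and $p-l$ fixed. Then
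\begin{equation}\label{e:sharp}
\E\Gamma_l(f_k,f_{-k})=\Bigl(\frac{\log2}{2\pi}+o(1)\Bigr)|k|^2\;,\qquad\Theta_{l,p}=o(|k|^2)\;.
\end{equation}
\end{lemma}

\begin{proof}
For the pairs in $\Gamma_l$, we have $|(f_k)_e-(f_k)_{e'}|^2\le CN^{-2}4^lw_l$. By Lemma~\ref{lem:mom}, the expected sum of $Y^2$ over these pairs is at most $CN^24^{-l}$. This gives the first bound in \eqref{e:rough}.

Lemma~\ref{lem:self} now gives $\Var\Gamma_l(f_k,f_{-q})\le Cw_lN^{-2}4^l|q|^2$. The set $\CQ_p$ has at most $CN^24^{-p}$ elements, so $\Theta_{l,p}\le C4^{l-p}w_l$. This settles the case $l\le p$.

Let $\phi$ be the uniform probability measure on a lattice square of side $2^p$. Its Fourier transform is bounded below on $\CQ_p$. By Plancherel's identity and translation invariance,
\begin{equation}\label{e:Planch}
\Theta_{l,p}\le C4^pN^2\Var\Gamma_l(f_k,\phi)\;.
\end{equation}
We also have
\[
|\Gamma_l(f_k,\phi)|^2\le CN^{-2}4^lw_l\,4^{-2p}\mu_{2^{l-1}}(B(0,2^p))^2\;.
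\]
For $l>p$, the last bound of Lemma~\ref{lem:mom} then yields $\Theta_{l,p}\le C2^{-\gamma(l-p)}w_l$.

We turn to \eqref{e:sharp}, and may assume that $k/|k|\to\hat k$. For the pairs in $\Gamma_l$,
\[
N\bigl((f_k)_e-(f_k)_{e'}\bigr)=2\mathrm i\exp(\mathrm ik\cdot e)\,k\cdot(e-e')+o(2^l|k|)\;.
\]
Hence $N2^l|k|^{-1}\Gamma_l(f_k,\phi)$ is the integral of a bounded function against the measure in Proposition~\ref{prop:limit}. This function is supported in a compact set off the diagonal, and it converges locally uniformly outside a closed null set. The remaining assumption of that proposition holds by Proposition~\ref{prop:all}. So the integral converges in probability to a constant, and in $L^2$ by Lemma~\ref{lem:mom}. With \eqref{e:Planch}, this gives $\Theta_{l,p}=o(|k|^2)$.

For the mean, translation invariance lets us restrict $e$ to a square of side $2^l$. The same argument shows that $|k|^{-2}\E\Gamma_l(f_k,f_{-k})$ converges to
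\[
\int_{1/2\le|z|_\infty<1}\frac{(\hat k\cdot z)^2}{2\pi^2|z|^4}\,dz=\frac{\log2}{2\pi}\;.\qedhere
\]
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
The operators $\CH$ and $\E H^{-1}$ are Fourier multipliers. By \eqref{e:H}, the symbol of $\CH$ is
\begin{equation}\label{e:symbol}
\hat\CH(k)=(\beta I+O(1))\lambda(k)+\sum_i\sum_l\E\Gamma^i_l(f_k,f_{-k})\,\alpha_i\otimes\alpha_i\;.
\end{equation}
Let $f=\xi f_k$ for a unit vector $\xi\in\mathbb C^m$. The first term in \eqref{e:H} contributes at most $C|k|^2$ to $\E\|(H-\CH)f\|_{-1}^2$, because $U''=I+O(1/\beta)$ in $L^2$. For the other terms, we apply Cauchy--Schwarz to the sum over $l$. This gives
\begin{equation}\label{e:fluct}
\E\|(H-\CH)f\|_{-1}^2\le C|k|^2+C\sum_i\sum_{l,p}2^{\gamma|l-p|/2}\Theta^i_{l,p}\;.
\end{equation}

\smallskip\emph{Step 1: a bound of the right order.}
By Lemma~\ref{lem:chain} and Proposition~\ref{prop:all}, the limits \eqref{e:sharp} hold along every sequence with $\beta\to\infty$, $l\to\infty$ and $2^l|k|\to0$. After enlarging $\beta_0$ a last time, we can thus find $R$ such that
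\[
\E\Gamma^i_l(f_k,f_{-k})\ge\frac{\log2}{4\pi}|k|^2\qquad\text{for }\beta\ge\beta_0\text{ and }R\le2^l\le\frac1{R|k|}\;.
\]
Since the $\alpha_i$ span $\R^m$, it follows that $\hat\CH(k)\ge c\lambda(k)(\beta+\ell_k)$. By \eqref{e:rough}, the right hand side of \eqref{e:fluct} is at most $C|k|^2(1+\ell_k)$. Lemma~\ref{lem:sandwich} then gives
\begin{equation}\label{e:weak}
\hat\CH(k)^{-1}\le\hat C(k)\le\widehat{\E H^{-1}}(k)\le\Bigl(1+\frac C\beta\Bigr)\hat\CH(k)^{-1}\le\frac C{\lambda(k)(\beta+\ell_k)}\;.
\end{equation}

\smallskip\emph{Step 2: concentration at fixed temperature.}
We claim that every sequence with $\beta\ge\beta_0$, $r\to\infty$ and $N/r\to\infty$ concentrates.

Let $\nu$ be the difference of the uniform measures on two fixed squares, dilated by $r$. Then $\|\nu\|_{-1}$ is bounded and $\|\nu\|_{\ell^2}\to0$. By \eqref{e:weak},
\begin{equation}\label{e:small}
\E\scal{\alpha_i\nu,H^{-1}\alpha_i\nu}\to0\;.
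\end{equation}
By \eqref{e:BL}, this takes care of the averages of $b$.

Now fix a constraint, and let $\mu$ be the normalised energy measure of its minimiser. The derivative of $X$ with respect to $b$ is
\[
\partial_hX=\int(h_e-h_e^{(p)})\,d\mu+\Bigl(\int h_e^{(p)}d\mu-2\bar h\Bigr)\;.
\]
By (a) and \eqref{e:coarse}, the first functional has squared $\|\cdot\|_{-1}$ norm at most $C_\fo\mathsf D2^{-\gamma p}$. For fixed $p$, the second is a combination, with bounded coefficients, of a bounded number of deterministic functionals satisfying \eqref{e:small}. Hence \eqref{e:BL} gives $\limsup\Var X\le C_\fo2^{-\gamma p}$. We let $p\to\infty$ and treat $X^*$ in the same way.

\smallskip\emph{Step 3: conclusion.}
By Step 2, the limits \eqref{e:sharp} hold as $l\to\infty$ and $2^l|k|\to0$, uniformly in $\beta\ge\beta_0$ and $N$. Fix $\delta>0$. The bounds \eqref{e:rough} show that the scales excluded by these conditions contribute $O_\delta(|k|^2)$ to \eqref{e:symbol} and \eqref{e:fluct}. They also show that the terms of \eqref{e:fluct} with $|l-p|$ large enough contribute at most $\delta|k|^2(1+\ell_k)$.

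There are $\ell_k/\log2+O_\delta(1)$ remaining scales, and \eqref{e:sharp} applies to them. Therefore
\[
\bigl\|\hat\CH(k)-\lambda(k)A(\ell_k)\bigr\|+\E\|(H-\CH)f\|_{-1}^2\le|k|^2(C_\delta+C\delta\ell_k)\;.
\]
Since $A(\ell_k)\ge c(\beta+\ell_k)$, Lemma~\ref{lem:sandwich} now shows that both $\hat\CH(k)^{-1}$ and $\hat C(k)$ equal $A(\ell_k)^{-1}/\lambda(k)$, up to a relative error $C\delta+C_\delta/(\beta+\ell_k)$.
\end{proof}

\subsection{Gaussian fluctuations}

\begin{proof}[Proof of Theorem~\ref{theo:CLT}]
By Lemma~\ref{lem:sandwich} and the Cram\'er--Wold device, it suffices to show that $\Var\scal{\nu,t}$ and $\scal{\nu,\CH^{-1}\nu}$ both have the stated asymptotics, for each relevant $\nu$. Both are Fourier sums. Their multipliers are bounded by $CA(\ell_k)^{-1}/\lambda(k)$, and they are asymptotic to $A(\ell_k)^{-1}/\lambda(k)$ as $k\to0$.

For the first claim, Poisson summation shows that the Fourier transform of the test function is $\hat\psi(rk)+O(r^{-2}|k|)$. The matrix $A(\log r)A(\ell_k)^{-1}$ is bounded by $C(1+\log_+(r|k|))$, and it tends to $I$ for fixed $rk$. The claim follows by dominated convergence.

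For the second claim, consider the sums
\[
N^{-2}\sum_{q\in\CQ_p}\frac{|\exp(\mathrm iq\cdot x)-1|^2}{\lambda(q)}\;.
\]
They are bounded by $C\min(1,|x|^24^{-p})$, and they converge to $\pi^{-1}\log2$ as $p\to\infty$ and $2^{-p}|x|\to\infty$. Summing over $p$ gives $(1+o(1))\Sigma(x)$. Indeed, boundedly many values of $p$ contribute only $O(1/\beta)$, whereas $\beta\Sigma(x)\to\infty$ uniformly in $\beta\ge\beta_0$.
\end{proof}

\subsection{The hyperbolic model}

\begin{proof}[Proof of Theorem~\ref{theo:heat}]
Under $\P^o$, the density of $t$ is proportional to $\exp(-S(t)+\bar\alpha\cdot\sum_{x\ne0}t_x)$. This expression does not change when a constant is added to $t$, since spanning trees have $N^2-1$ edges. Height differences under $\P^o$ therefore have the same law as under
\begin{equation}\label{e:tilt}
\frac{\exp(-\bar\alpha\cdot t_0)}{\E\exp(-\bar\alpha\cdot t_0)}\,\P\;.
\end{equation}
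In the present case $\bar\alpha=n$.

Since $\log N=O(\beta)$, the bound \eqref{e:subG} shows that $t_0$ has bounded exponential moments of every order under $\P$. By \eqref{e:weak} and Lemma~\ref{lem:sandwich}, every limit point of $(t_0,t_x-t_0)$ is Gaussian. By Theorem~\ref{theo:CLT}, $\Var(t_x-t_0)\to v$. By translation invariance, the covariance of $t_0$ and $t_x-t_0$ tends to $-v/2$.

After tilting, the height of $u_x$ therefore converges under $\P^o$ to $\mathcal N(nv/2,v)$. This is the law of the height of Brownian motion at time $v$, since $\frac12\Delta_g$ acts on functions of $t$ as $\frac12\partial_t^2+\frac n2\partial_t$.

The law of $u_x$ is invariant under rotations about $o$. In polar coordinates $(d,\omega)$ one has $\exp(t)=\cosh d+\omega_1\sinh d$, so tightness of the height implies tightness of $u_x$. Finally, a radial probability measure is determined by the law of its height. Indeed, the integral of $\exp(-(\frac n2+\mathrm i\xi)t)$ against it is its spherical transform, and this transform is injective \cite{Gan}. Every limit point is thus the heat kernel at time $v$.
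\end{proof}

\appendix
\section{Symbolic index}

\begin{center}
\begin{tabular}{lll}
Symbol & Meaning & Section\\\hline
$A(\ell)$ & Stiffness given by the Ricci flow & 1.1\\
$\P$, $\P^o$ & Translation invariant and pinned laws & 1.2\\
$b$, $\CE$, $Y$ & Medium, energy, transfer current matrix & 2\\
$H$, $\CH$, $\Gamma$ & Hessian, its mean, its long-range part & 2\\
$\kappa$, $\kappa^*$, $W$ & Capacities and their product & 3.1\\
$X$, $X^*$ & Normalised logarithms of minimal energies & 3.3\\
$\CG$, $\mathsf D$, $\gamma$ & Good event, spreading constant and exponent & 4.2\\
$\Gamma_l$, $\Theta_{l,p}$ & One scale of $\Gamma$ and its fluctuations & 5.1
\end{tabular}
\end{center}

\end{document}
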